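\documentclass{amsart}

\usepackage{amssymb, amsthm, mathrsfs}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}

\numberwithin{equation}{section}

\newcommand{\Order}{\mathcal{O}}
\newcommand{\isomto}{\overset{\sim}{\to}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\RP}{\mathrm{RP}}
\newcommand{\afl}{\mathrm{afl}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\pr}{\mathrm{pr}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
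\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\sheafhom}{\mathscr{H}\mkern-5mu\mathit{om}}

\title{Duality for geometric $p$-primary nearby cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a $p$-primary version of Gabber's theorem that geometric nearby cycles commute with Verdier duality. The base is the ring of integers of any complete algebraically closed extension of $\Q_p$, the formal scheme may be singular, and the coefficients are arbitrary Zariski-constructible complexes. The duality takes place on Kato's relatively perfect site of the reduction modulo $p$. We deduce it from a duality for all overconvergent sheaves, and we also show that the nearby cycle functor on this site is conservative.
\end{abstract}

\maketitle

\tableofcontents


\section{Introduction}

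This paper builds on the duality theory for $p$-primary \'etale cohomology of Kato \cite{Kat86}, \cite{Kat87} and Kato--Suzuki \cite{KS19}. That theory replaces the small \'etale site of an $\F_p$-scheme $Y$ by the site $Y_{\RP}$ of \emph{relatively perfect} $Y$-schemes, those whose relative Frobenius morphism is invertible. When $Y$ is smooth of dimension $d$ over a perfect field, the logarithmic de Rham--Witt sheaf $\nu_n(d)$ is a dualizing object there \cite[Theorem 4.3]{Kat86}. Kato and Suzuki prove that the complexes $i^* Rj_* \Z/p^n\Z(s)$ attached to a smooth scheme over a henselian discrete valuation ring of mixed characteristic are dual to one another. They view this as a $p$-primary version of a special case of Gabber's theorem \cite[Th\'eor\`eme 4.2]{Ill94}, and they ask for singular schemes and constructible coefficients. Later work treats two-dimensional local rings and fields \cite{Suz21}, \cite{Gal25}, and modulus pairs in characteristic $p$ \cite{KM26}.

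Gabber's theorem itself concerns \emph{geometric} nearby cycles, which are formed over an algebraic closure of the base field. Here there is a difficulty already for the affine line with constant coefficients. The proof in \cite{KS19} pairs off the finitely many graded pieces of the Bloch--Kato filtration \cite{BK86}. Over the algebraic closure, the jumps of this filtration become dense, and the finiteness on which Kato's theory rests is lost.

We prove the geometric duality. Let $K$ be a complete algebraically closed nonarchimedean extension of $\Q_p$, with ring of integers $\Order_K$ and residue field $k$. Let $\fX$ be a flat formal $\Order_K$-scheme locally of finite type, and $X$ its rigid generic fiber. In place of the special fiber we use the nonreduced scheme
\[
	Y = \fX \otimes_{\Order_K} \Order_K/p .
\]
A relatively perfect $Y$-scheme $Y'$ has a canonical lifting, with generic fiber $X_{Y'}$. Put $\Lambda_n = \Z/p^n\Z$. For a complex $F$ of \'etale $\Lambda_n$-modules on $X$, the rule
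\[
	R\Psi F \colon Y' \mapsto R\Gamma(X_{Y'}, F)
\]
defines a complex on $Y_{\RP}$. Its restriction to the small \'etale site is the usual complex of nearby cycles.

If $\fX$ is smooth of relative dimension $d$, our dualizing complex $\cK_{\fX}$ is $\nu_n(d)[d]$, with cohomology taken in the almost flat topology. If $\fX$ is closed in a smooth formal scheme $\fP$, then $\cK_{\fX}$ is the complex of sections of $\cK_{\fP}$ with support in $Y$. The definitions are in Section \ref{sec: formulation}. Write $D_X = R\sheafhom(\,\cdot\,, \omega_X)$ for Verdier duality on $X$. The following is the main result; it is contained in Theorem \ref{thm: singular}.

\begin{Thm} \label{thm: intro}
Let $\fX$ be an $\Order_K$-flat closed formal subscheme of a smooth formal $\Order_K$-scheme. There is a trace morphism $R\Psi \omega_X \to \cK_{\fX}$ which induces an isomorphism
\[
	R\Psi (D_X F) \isomto R\sheafhom_{Y_{\RP}}(R\Psi F, \cK_{\fX})
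\]
for every bounded Zariski-constructible complex $F$ of $\Lambda_n$-modules on $X$. The complex $R\Psi F$ is its own bidual, and it is zero only if $F$ is zero.
\end{Thm}

Every $\fX$ is locally of this form, so there is no condition on the singularities of either fiber. For smooth $\fX$ we prove a duality that does not even require constructibility (Theorem \ref{thm: main}). The last assertion of Theorem \ref{thm: intro} has no counterpart for the usual prime-to-$p$ nearby cycles, which kill many nonzero sheaves.

As an example, let $L$ be the completion of $K(t_1, \dots, t_d)$ for the Gauss norm. Take $F = \Lambda_n(d)$ on affine $d$-space and evaluate at the generic point of $Y$. We obtain an exact sequence
\begin{align*}
	0 \to \Ext^1 \bigl( R^d\Psi \Lambda_n(d), \nu_n(d) \bigr)
	& \to H^1(L, \Z/p^n\Z) \\
	& \to \Hom \bigl( R^{d-1}\Psi \Lambda_n(d), \nu_n(d) \bigr),
\end{align*}
where $\Ext^1$ and $\Hom$ are taken on relatively perfect $\Order_L/p$-schemes with the almost flat topology. This is an analogue of Serre's local class field theory for a field whose valuation is not discrete.

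The proof does not use the Bloch--Kato filtration. We write $R\Psi F$ as the complex of fixed points of the $p$-th root operator on the cohomology of $F \otimes \cJ$, where $\cJ$ is a sheaf almost isomorphic to $\Order^+/p$. This cohomology is a Cartier module on $Y$ in the sense of \cite{BB11}. Two known ideas then apply. One is Kato's calculation of extensions of $\G_a$ by $\nu_1(d)$ \cite[Theorem 3.2]{Kat86}, based on Breen's theorem \cite{Bre81}; we adapt it in Proposition \ref{prop: Kato}. The other is the almost duality for $\Order^+/p$-cohomology, which goes back to Faltings \cite{Fal02} and was developed by Gabber, Zavyalov \cite{Zav25}, Bhatt--Lurie (see \cite[Theorem 3.4]{Bha20}) and Mann \cite{Man22}. That theory gives a coherent duality locally, and a duality with $\F_p$-coefficients for proper spaces and morphisms (see also \cite{LRZ24}). Propositions \ref{prop: generation}, \ref{prop: step one} and \ref{prop: step two} are variants of its results, the first two being close to Mann's Riemann--Hilbert correspondence for overconvergent sheaves. We prove them in the form we need. What is new is the local duality for the $p$-primary nearby cycles themselves, together with its site, dualizing complex and trace.

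We define $\cK_{\fX}$ using a chosen embedding, and do not discuss gluing over different embeddings. We also do not deduce the theorem of \cite{KS19} from ours, as it is stated on a different site.


\section{The relatively perfect site and Cartier modules}

Let $V = \Order_{K^\flat}$, with maximal ideal $\fm$. Choose $\varpi \in V$ with $\varpi^\sharp = p$, so that $V/\varpi = \Order_K/p$. The word ``almost'' refers to $\fm$, or to the maximal ideal $\fm_K$ of $\Order_K$. A complex $M$ over a $V$-algebra is \emph{firm} if $\fm \otimes_V M \isomto M$. In this case $M \otimes^L (\,\cdot\,)$ and $R\Hom(M, \,\cdot\,)$ turn almost isomorphisms into isomorphisms. We write $\Lambda = \Lambda_1$ and $\varphi$ for Frobenius. Derived categories are regarded as $\infty$-categories, and big sites are cut off at a suitable cardinal as in \cite[\S 4]{Sch17}.

The site $Y_{\RP}$ carries the \'etale topology. We describe a complex on it by its derived sections on small enough affine objects. If the target satisfies descent, $R\Hom$ may be computed in presheaves on these objects.

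We call units $T = (T_1, \dots, T_d)$ of an $\F_p$-algebra $S$ a \emph{$p$-basis} if every $s \in S$ is uniquely of the form
\[
	s = \sum_{\alpha \in \{0, \dots, p-1\}^d} s_\alpha^p T^\alpha .
\]
We then put $\lambda(s) = s_0$. Such a ring is reduced and its Frobenius is finite free. If it is a $V$-algebra, reducedness implies that its $\varpi$-power torsion is almost zero. An $S$-algebra is relatively perfect exactly when it has $T$ as a $p$-basis. Recall also that relatively perfect morphisms are formally \'etale \cite[\S 1]{Kat86}.

\begin{Prop} \label{prop: lifting}
Let $S$ have a $p$-basis and let $\fa \subset S$ be a finitely generated ideal.
\begin{enumerate}
\item Every relatively perfect $S/\fa$-algebra $B'$ is the reduction of a unique $\fa$-adically complete relatively perfect $S$-algebra $S'$. For every $\fa$-adically complete $S$-algebra $R$ we have $\Hom_S(S', R) = \Hom_S(B', R/\fa R)$.
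\item For any relatively perfect $S$-algebra $R$ with $\fa$-adic completion $\hat R$, we have $R\Gamma_{\fa}(R) \isomto R\Gamma_{\fa}(\hat R)$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) Put $\fa_l = \varphi^l(\fa) S$ and $S'_l = B' \otimes_{S, \varphi^l} S$. This is relatively perfect over $S/\fa_l$, and the relative Frobenius of $B'$ identifies $S'_{l+1}/\fa_l S'_{l+1}$ with $S'_l$. As $\fa$ is finitely generated, $S' = \varprojlim S'_l$ is complete and $S'/\fa_l S' = S'_l$. Base change along the finite free map $\varphi$ commutes with the limit, so $S'$ is relatively perfect. The rest follows from formal \'etaleness.

(2) Let $f = (f_1, \dots, f_m)$ generate $\fa$. Since Frobenius is flat on $R$, the Koszul homology satisfies $H_q(f^p; R) = \varphi^* H_q(f; R)$. The transition map to $H_q(f; R)$ is the linearization of the Frobenius of the simplicial ring $R \otimes^L_{\F_p[x_1, \dots, x_m]} \F_p$, where $x_j \mapsto f_j$. This is zero for $q > 0$ by \cite[Proposition 11.6]{BS17}. The same holds for each $f^{p^l}$, so $\hat R$ is the derived completion of $R$. Derived completion does not change $R\Gamma_{\fa}$.
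\end{proof}

Let $R$ be an $\F_p$-algebra or a sheaf of such. A \emph{Cartier module} is an $R$-module $M$ with a linear map $C \colon \varphi_* M \to M$. Equivalently, it is a left module over the ring $R[C] = \bigoplus_{l \ge 0} C^l R$ in which $C r^p = r C$. The functorial resolution
\[
	0 \to R[C] \otimes_R \varphi_* M \to R[C] \otimes_R M \to M \to 0
\]
gives a distinguished triangle
\begin{equation} \label{eq: Cartier triangle}
	R\Hom_{R[C]}(M, M') \to R\Hom_R(M, M') \to R\Hom_R(\varphi_* M, M'),
\end{equation}
whose second map is $u \mapsto uC - Cu$. For a complex $M$ with an operator $C$, let $\Sol M$ be the mapping fiber of $C - 1$. It does not change when $M$ is replaced by $\varinjlim_C M$.

For the rest of this section, $S$ is a $\varpi$-adically complete $V$-algebra with $p$-basis $T$, and $B = S/\varpi$. For a relatively perfect $B$-algebra $B'$, we always denote by $S'$ its $\varpi$-adically complete lifting. Put $J = \varpi^{-1}\fm/\fm$, which is a firm and flat $V/\varpi$-module. Define Cartier modules
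\[
	N(B') = J \otimes_V B' \ \subset \ N_\infty(B') = (K^\flat/\fm) \otimes_V S',
	\qquad C(x \otimes s) = x^{1/p} \otimes \lambda(s).
\]
The first is the $\varpi$-torsion of the second, since $\fm \otimes_V S'$ is torsion-free. Both are \'etale sheaves with no higher cohomology on affine objects. As $C$ is locally nilpotent on $N_\infty/N$, we have $\Sol N \isomto \Sol N_\infty$.

Relative perfectness gives $S' \otimes_S S[C] = S'[C]$. Hence a complex $M$ of $S[C]$-modules defines a complex of presheaves
\[
	\underline{\Sol}\, M \colon B' \mapsto \Sol(S' \otimes_S^L M).
\]
For $M = N_\infty(B)$ this is $\Sol N_\infty$.

\begin{Prop} \label{prop: Kato}
For every complex $M$ of $S[C]$-modules, the functor $\underline{\Sol}$ induces an isomorphism
\[
	R\Hom_{S[C]}(M, N_\infty(B)) \isomto R\Hom_{B_{\RP}}(\underline{\Sol}\, M, \Sol N_\infty),
\]
where the right side is taken $\Lambda$-linearly.
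\end{Prop}

\begin{proof}
Write $Q = N_\infty(B)$. Both sides turn colimits in $M$ into limits, so we may take $M = S[C]$. On $S'[C]$ the map $C - 1$ is injective, and $S'$ maps bijectively to its cokernel. Thus $\underline{\Sol}\, M = \G[-1]$, where $\G(B') = S'$. It suffices to prove the following two statements.
\begin{itemize}
\item[(a)] The complex $R\Hom(\G, N_\infty)$ is a group $E$ in degree $0$.
\item[(b)] The map $C - 1$ is injective on $E$, and the map sending $q$ to $(s \mapsto sq)$ is a bijection $Q \to E/(C-1)E$.
\end{itemize}

Let $\Pi_l$ be the polynomial ring over $S$ in variables $x_{l, \alpha}$, $\alpha \in \{0, \dots, p^l - 1\}^d$. Write $x = x_{0,0}$. Let $\Pi$ be the colimit of the $\Pi_l$ along the maps
\[
	x_{l, \alpha} \mapsto \sum_{\beta \in \{0, \dots, p-1\}^d} x_{l+1, \alpha + p^l \beta}^p \, T^\beta,
\]
so that $x = \sum_\alpha x_{l, \alpha}^{p^l} T^\alpha$. Then $\Pi$ is the free relatively perfect $S$-algebra on $x$, and $\Pi/\varpi$ represents $\G$.

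Mac Lane's resolution \cite{Mac57} of an $\F_p$-vector space $A$ is functorial, and its terms are direct summands of finite sums of the $\F_p[A^m]$. Applying it to $\G$, we obtain
\[
	\Ext^q(\G, N_\infty) = \varinjlim_l \bigoplus_\alpha Q \otimes_{\F_p} \mathcal{E}^q .
\]
Here $\mathcal{E}^q$ is the $\F_p$-linear $\Ext^q(\G_a, \G_a)$ on all $\F_p$-algebras, and the $l$-th term is the $\Ext$ group of the vector group $\Spec \Pi_l$ with values in the quasi-coherent sheaf $Q$. Breen's theorem says that the higher $\F_p$-linear self-extensions of $\G_a$ vanish on perfect schemes (\cite[Th\'eor\`eme 0.1]{Bre81}, \cite[Theorem A.1]{Mat22}). So for $q > 0$, each element of $\mathcal{E}^q$ is killed by pullback along some $\varphi^m$. The components of $\Spec \Pi_{l+m} \to \Spec \Pi_l$ have the form $y \mapsto T^\beta y^{p^m}$. They become $\varphi^m$ composed with a linear map after the base change $S \to S^{1/p^m}$. This base change is injective on our $\Ext$ groups, because $S$ is a direct summand of $S^{1/p^m}$. This proves (a).

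The group $E \subset Q \otimes_S \Pi$ is spanned by the elements $q\, x_{l, \alpha}^{p^j}$. Give $x_{l, \alpha}$ the degree $p^{-l}$. Then $E$ is the direct sum of its parts $E_m$ of degree $p^m$, $m \in \Z$, and $C E_m \subset E_{m-1}$. Considering the top component shows that $C - 1$ is injective. We have
\[
	C^j(q\, x_{l, \alpha}^{p^j}) = C^j(q)\, x_{l, \alpha}, \qquad
	C^l(q x) = \sum_\alpha C^l(T^\alpha q)\, x_{l, \alpha}.
\]
The map $q \mapsto (C^l(T^\alpha q))_\alpha$ is a bijection $Q \to Q^{p^{ld}}$, since $T$ is a $p$-basis consisting of units. Hence for each $e \in E_m$ there is $\rho(e) \in Q$ such that $C^j e = C^{j-m}(\rho(e) x)$ for all large $j$. It is unique, as we see by evaluating at the points $x = T^\alpha$. The resulting map $\rho \colon E \to Q$ satisfies $\rho C = \rho$ and $\rho(qx) = q$, and $e \equiv \rho(e) x$ modulo $(C-1)E$. This proves (b).
\end{proof}


\section{Formulation of the duality} \label{sec: formulation}

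Let $\fX$, $X$ and $Y$ be as in the introduction. We regard $X$ as a diamond \cite{Sch17}. For a $Y$-scheme $Y'$, let $X_{Y'} \to X$ be the v-sheaf whose sections over an affinoid perfectoid $\Spa(R, R^+) \to X$ are, locally, the $Y$-morphisms $\Spec R^+/p \to Y'$. This construction commutes with base change in $\fX$. If $Y'$ is relatively perfect, then $X_{Y'}$ is a locally spatial diamond, and \'etale coverings of $Y'$ give \'etale coverings of $X_{Y'}$ (see Proposition \ref{prop: tower} and the paragraph after it). So $R\Psi F(Y') = R\Gamma(X_{Y'}, F)$ defines a functor
\[
	R\Psi \colon D^+(X_{\et}, \Lambda_n) \to D^+(Y_{\RP}, \Lambda_n).
\]
We omit pullbacks of $F$ from the notation.

An \'etale sheaf on $X$ is \emph{overconvergent} if all specialization maps between its stalks are bijective \cite[\S 8.2]{Hub96}. Sheaves on the Berkovich space have this property, and so do Zariski-constructible sheaves \cite{BH22}. We write $D^b_{\mathrm{zc}} \subset D^b_{\mathrm{oc}}$ for the categories of bounded complexes with Zariski-constructible, respectively overconvergent, cohomology sheaves.

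The \emph{almost flat topology} on relatively perfect $Y$-schemes is generated by Zariski coverings and almost faithfully flat morphisms of affine objects. Denote this site by $Y_{\afl}$ and the change of topology by $\varepsilon \colon Y_{\afl} \to Y_{\RP}$. Suppose that $\fX$ is smooth of pure relative dimension $d$. Let $\nu_n(d)$ be the sheaf on $Y_{\afl}$ associated with $Y' \mapsto \Gamma(Y' \otimes k, W_n\Omega^d_{\log})$, and put
\[
	\cK_n = R\varepsilon_* \nu_n(d).
\]

\begin{Thm} \label{thm: main}
Let $\fX$ be smooth of pure relative dimension $d$.
\begin{enumerate}
\item \label{item: trace}
The complex $\varepsilon^* R\Psi \Lambda_n(d)$ lies in degrees $[0, d]$. There is a canonical morphism
\[
	\Tr \colon R\Psi \Lambda_n(d) \to \cK_n[-d]
\]
which sends a symbol $\{x_1, \dots, x_d\}$ of units of a canonical lifting to $\dlog [\bar x_1] \wedge \dots \wedge \dlog [\bar x_d]$.
\item \label{item: duality}
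For every $F \in D^b_{\mathrm{oc}}(X, \Lambda_n)$ and every $Y' \in Y_{\RP}$, the map $u \mapsto \Tr \circ R\Psi(u)$ is an isomorphism
\[
	R\Hom_{X_{Y'}}(F, \Lambda_n(d)) \isomto R\Hom_{Y'_{\RP}}(R\Psi F, \cK_n[-d]).
\]
\item \label{item: conservative}
If $F \in D^b_{\mathrm{oc}}(X, \Lambda_n)$ and $R\Psi F = 0$, then $F = 0$.
\end{enumerate}
\end{Thm}

Now let $\iota \colon \fX \to \fP$ be a closed immersion, with $\fX$ flat over $\Order_K$ and $\fP$ smooth of pure relative dimension $d$. Put $P = \fP \otimes \Order_K/p$. Call an affine open $\Spf A \subset \fP$ \emph{small} if it is \'etale over a formal torus with coordinates $T$. Then $A/p = S_0/\varpi$ for some \'etale $V[T^{\pm 1}]$-algebra $S_0$, and $Y$ is cut out by a finitely generated ideal $\fa \subset S_0$ containing $\varpi$.

Let $Y' \in Y_{\RP}$ be affine and lie over $\Spf A$. Take its $\fa$-adically complete lifting over $S_0$, reduce modulo $\varpi$, and call the spectrum $P(Y')$. By Proposition \ref{prop: lifting} (1), we have $P(Y') \times_P Y = Y'$, and
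\begin{equation} \label{eq: adjunction}
	\Hom_P(P(Y'), P'') = \Hom_Y(Y', P'' \times_P Y)
\end{equation}
for all affine $P'' \in P_{\RP}$ over $\Spf A$. The morphism $P(Y') \to P$ factors through any open set containing the image of $Y'$, so $P(Y')$ is independent of the choices. We define
\[
	\cK_{\fX}(Y') = R\Gamma_{Y'}(P(Y'), \cK_n)[d].
\]
For $\fX = \fP$ this is $\cK_n[d]$. Likewise, the dualizing complex of the generic fiber is $\omega_X = R\iota^! \Lambda_n(d)[2d]$. By \cite[Theorem 3.21]{BH22}, the functor $D_X$ preserves Zariski-constructible complexes and satisfies biduality on them.

\begin{Thm} \label{thm: singular}
In this situation $\cK_{\fX}$ satisfies \'etale descent, and the trace of $\fP$ induces a morphism $R\Psi \omega_X \to \cK_{\fX}$. For every $F \in D^b_{\mathrm{zc}}(X, \Lambda_n)$, the pairing
\[
	R\Psi (D_X F) \otimes^L R\Psi F \to R\Psi \omega_X \to \cK_{\fX}
\]
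identifies each factor with $R\sheafhom_{Y_{\RP}}(\,\cdot\,, \cK_{\fX})$ of the other. Moreover $R\Psi F = 0$ implies $F = 0$.
\end{Thm}

The remaining sections contain the proofs of these two theorems.


\section{Perfectoid covers of canonical liftings} \label{sec: covers}

In this section $\fX = \Spf A$ is smooth and small, with coordinates $T$, and $B = A/p = S_0/\varpi$. Let $X_\infty \to X$ be obtained by adjoining all $p$-power roots of the $T_i$. It is a torsor under $\Gamma = \Z_p(1)^d$. Put $\Delta = (\Z[1/p] \cap [0, 1))^d$. For $a \in \Delta$, the group $\Gamma$ acts on $T^a$ through a character whose order is the denominator of $a$. Let $\zeta_a$ generate the image of this character. Fix a compatible system $\epsilon \in V$ of primitive $p$-power roots of unity.

Let $Y' = \Spec B'$ be relatively perfect over $Y$. Write $X' = X_{Y'}$ and $X'_\infty = X' \times_X X_\infty$. Let $S'_\infty$ be the completed perfection of $S'$. Since $T$ is a $p$-basis of $S'$, the cotangent complex of $S'$ over $\F_p[T^{\pm 1}]$ vanishes. So $S'$ lifts uniquely and functorially to a $p$-complete, $p$-torsion-free $\Z_p[T^{\pm 1}]$-algebra $\bS'$. This is a $W(V)[T^{\pm 1}]$-algebra, formally \'etale modulo each power of $p$. Let $\xi$ generate the kernel of $W(V) \to \Order_K$. We call $A' = \bS'/\xi$ the \emph{canonical lifting} of $B'$, following \cite{Kat82}.

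\begin{Prop} \label{prop: tower}
The sheaf $X'$ is the diamond of the generic fiber of $\Spf A'$. There are decompositions into completed direct sums
\[
	W(S'_\infty) = \widehat{\bigoplus}_{a \in \Delta} \bS' T^a, \qquad
	A'_\infty := W(S'_\infty)/\xi = \widehat{\bigoplus}_{a \in \Delta} A' T^a,
\]
and $X'_\infty$ is the affinoid perfectoid generic fiber of $\Spf A'_\infty$. The group $\Gamma$ preserves each $\bS' T^a$ and acts trivially on $\bS'/([\epsilon] - 1)$.
\end{Prop}

\begin{proof}
The perfection of $S'$ is $\bigoplus_a S' T^a$. The first decomposition follows by uniqueness of liftings, and it gives the second. The ring $A'_\infty$ is perfectoid, so its summand $A'$ is $p$-complete. For $B' = B$ we have $A' = A$. By formal \'etaleness, $A$-morphisms $A' \to R^+$ correspond to $B$-morphisms $B' \to R^+/p$. This identifies $X'$, and hence $X'_\infty$.

Let $\gamma_i$ be the $i$-th generator of $\Gamma$ determined by $\epsilon$. By formal \'etaleness, $\bS'$ has a unique $W(V)$-automorphism which multiplies $T_i$ by $[\epsilon]$, fixes the other $T_j$, and is the identity modulo $[\epsilon] - 1$. Extend it to $W(S'_\infty)$ by $T^a \mapsto [\epsilon^{a_i}] T^a$. As $\xi$ divides $[\epsilon] - 1$, this extension agrees with $\gamma_i$ modulo $\xi$. By the tilting equivalence it is $\gamma_i$.
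\end{proof}

\'Etale morphisms lift to \'etale morphisms of canonical liftings. For a singular formal scheme, embed it locally into a smooth $\fP$; then $X_{Y'}$ is the base change of the diamond attached to $P(Y')$. This justifies the definition of $R\Psi$ in Section \ref{sec: formulation}.

Consider the following sheaves on $X'_{\et}$, where $\Order^{\flat\circ\circ}$ consists of the topologically nilpotent sections of $\Order^\flat$:
\[
	\cR = \Order^+/p = \Order^{\flat+}/\varpi, \qquad
	\cI_n = W_n(\Order^\flat)/W_n(\Order^{\flat\circ\circ}),
\]
\[
	\cJ = \cI_1[\varpi] = J \otimes_V \cR, \qquad \cJ' = \cI_1[\varpi^{1/p}].
\]
The ring $\cR$ is a $B'$-algebra, flat over $V/\varpi$. The sheaf $\cI_n$ is flat over $\Lambda_n$, and $\cI_n/p = \cI_1$. The operator $C = \varphi^{-1}$ acts on $\cI_n$. It makes $\cJ$ a Cartier module over $\cR$ and gives $\varphi_* \cJ \isomto \cJ'$. We have $\cI_1 = \varinjlim_C \cJ$. Solving $x^{1/p} - x = y$ on stalks shows that
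\begin{equation} \label{eq: AS}
	\Lambda \isomto \Sol \cJ, \qquad \Lambda_n \isomto \Sol \cI_n .
\end{equation}

On an affinoid perfectoid $\Spa(R, R^+)$, the sheaf $\cR$ is almost acyclic, with sections almost $R^+/p$ \cite[Proposition 8.8]{Sch17}. By firmness, $\cJ$, $\cJ'$ and $\cI_n$ are acyclic there, and $\cI_n$ has sections $W_n(R^\flat)/W_n(R^{\flat\circ\circ})$. These groups are compatible with cofiltered limits of affinoid perfectoids. Hence cohomology on $X'$ is the $\Gamma$-cohomology of the sections on $X'_\infty$, and is computed by a Koszul complex in degrees $[0, d]$. In particular,
\begin{equation} \label{eq: cohomology of J}
	R\Gamma(X', \cJ) = R\Gamma \Bigl( \Gamma, \bigoplus_{a \in \Delta} N(B') T^a \Bigr),
\end{equation}
where $\Gamma$ acts trivially on $N(B')$, and
\begin{equation} \label{eq: formula for C}
	C \bigl( (x \otimes s) T^a \bigr) = \sum_\alpha (x^{1/p} \otimes s_\alpha) T^{(a + \alpha)/p}.
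\end{equation}

\begin{Prop} \label{prop: generation}
Let $F \in D^b_{\mathrm{oc}}(X, \Lambda)$. Let $G$ be $F \otimes \cJ$ or $F \otimes \cJ'$ on $X$, and let $G'$ be the complex defined in the same way on $X'$.
\begin{enumerate}
\item We have $R\Gamma(X, G) \otimes_B^L B' \isomto R\Gamma(X', G')$.
\item The complex $G$ belongs to the localizing subcategory of $D(X_{\et}, \cR)$ generated by $\cJ$.
\item If $R\Gamma(X, G) = 0$, then $G = 0$.
\end{enumerate}
\end{Prop}

\begin{proof}
Put $B_\infty = A_\infty/p$. For an affinoid perfectoid $U = \Spa(R, R^+)$ over $X_\infty$, let $G_U$ be the complex defined like $G$ on $U$. We claim that
\begin{equation} \label{eq: perfectoid base change}
	R\Gamma(X_\infty, G) \otimes^L_{B_\infty} R^+/p \isomto R\Gamma(U, G_U).
\end{equation}
We may assume that $F$ is a sheaf. Choose an affinoid pro-\'etale covering $Z_0 \to X_\infty$ with $Z_0$ strictly totally disconnected \cite[Lemma 7.18]{Sch17}. All terms $Z_m$ of its \v{C}ech nerve are strictly totally disconnected. Being overconvergent, $F|_{Z_m}$ comes from the profinite set $\pi_0(Z_m)$. It is therefore a filtered colimit of sheaves that are constant of finite rank on the members of a finite open partition. It follows that
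\[
	R\Gamma(Z_m, G) \otimes^L_{B_\infty} R^+/p \isomto R\Gamma(Z_m \times_{X_\infty} U, G_U).
\]
Indeed, for constant $F$ this holds by tilting, firmness and the Tor-independence of perfect rings \cite[Lemma 3.16]{BS17}. The ring $S_0$, and so its perfection, has weak global dimension at most $d + 1$. Since $R^{\flat+}$ is $\varpi$-torsion-free, $R^+/p$ has finite Tor-dimension over $B_\infty$. So the tensor product commutes with totalization in $m$, and \eqref{eq: perfectoid base change} follows.

For $U = X'_\infty$, the ring $R^+/p$ is almost $B_\infty \otimes_B B'$, and $B_\infty$ is free over $B$. Taking $\Gamma$-cohomology in \eqref{eq: perfectoid base change} gives (1).

Quasi-compact separated objects of $X_{\et}$ have cohomological dimension at most $2d$ \cite[Corollary 2.8.3]{Hub96}. So $R\Gamma(X, \,\cdot\,)$ and $R\Gamma(X_\infty, \,\cdot\,)$ commute with direct sums of unbounded complexes. Hence the complexes $H \in D(X_{\et}, \cR)$ for which
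\[
	R\Gamma(X_\infty, H) \otimes^L_{B_\infty} \cR \to H|_{X_\infty}
\]
is an isomorphism form a localizing subcategory $\mathcal{T}$. Sheafifying \eqref{eq: perfectoid base change} shows that it contains $G$ and $\cJ$. Suppose that $H \in \mathcal{T}$ and $R\Gamma(X, H) = 0$. For a finite layer $\pi \colon X_m \to X$ of the tower, $\pi_* \Lambda$ is an iterated extension of copies of $\Lambda$, because $\Gamma$ is a pro-$p$ group. Thus $R\Gamma(X_m, H) = 0$. In the limit $R\Gamma(X_\infty, H) = 0$, and so $H = 0$. This proves (3).

Since $\cR$ is a compact object, there is a triangle $G_1 \to G \to G_2$ with $G_1$ in the localizing subcategory generated by $\cR$ and $R\Gamma(X, G_2) = 0$. Tensor it with $\fm$. This does not change $G$, and $\fm \otimes_V \cR \cong \cJ$, so we may assume that $G_1$ is generated by $\cJ$. Then $G_2 \in \mathcal{T}$, so $G_2 = 0$. This proves (2).
\end{proof}


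\section{Trace morphisms and symbols}

We now prove Theorem \ref{thm: main} \eqref{item: trace}. For an affine $Y' = \Spec B'$ lying over a small open of $\fX$, put
\[
	H_n(B') = H^d(X', \cI_n(d)).
\]
This is the top cohomology group. So \eqref{eq: AS} and truncation give a morphism
\begin{equation} \label{eq: pretrace}
	R\Psi \Lambda_n(d) \to (\Sol H_n)[-d],
\end{equation}
which does not involve coordinates. We will identify $\Sol H_n$ with $\cK_n$. For the calculations we use the notation of Section \ref{sec: covers}. By \eqref{eq: cohomology of J},
\[
	H^d(X', \cJ(d)) = \bigoplus_{a \in \Delta} \bigl( N(B')/(\zeta_a - 1) N(B') \bigr) T^a .
\]
Let $\tau \colon H^d(X', \cJ(d)) \to N(B')$ be the projection to the component $a = 0$.

\begin{Prop} \label{prop: top cohomology} \mbox{}
\begin{enumerate}
\item The map $\tau$ is a surjection of $B'[C]$-modules whose kernel is killed by $C$. Hence $H_1 = \varinjlim_C N$ and $\Sol H_1 = \Sol N$, and for $n = 1$ the morphism \eqref{eq: pretrace} is the one induced by $\tau$.
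\item The module $H_n(B')$ is flat over $\Lambda_n$, and $H_n/p^m = H_m$ for $m \le n$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) In \eqref{eq: formula for C}, the exponent $0$ arises only from $a = \alpha = 0$. So $\tau$ commutes with $C$. If $a \ne 0$, each exponent $b = (a + \alpha)/p$ has denominator at least $p^2$. Normalize the valuation by $v(\varpi) = 1$. For $x \in \varpi^{-1}\fm$ we get
\[
	v(x^{1/p}) - v(\zeta_b - 1) > -\frac{1}{p} - \frac{1}{p(p-1)} \ge -1 .
\]
Thus $x^{1/p} \in (\zeta_b - 1) J$, and $C$ kills the component $a$.

(2) The second assertion is the right exactness of $H^d$. For the first, we use twice the fact that a morphism to a flat $\Lambda_n$-module is invertible if it is so modulo $p$. Put $M = (W_n(K^\flat)/W_n(\fm)) \otimes_{W(V)} \bS'$. This fact gives $\cI_n(X'_\infty) = \bigoplus_a M T^a$, so $M$ is flat. Let $\pr$ be the projection to $M$, and $\psi = \pr \circ C|_M$. Since $\varphi^{-1}(\bS') = \bigoplus_\alpha \bS' T^{\alpha/p}$, we have $\pr \circ C = \psi \circ \pr$.

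The elements $\varphi^l([\epsilon] - 1)$ tend to $0$ in $W_n(V)$. Therefore, for given $y \in \cI_n(X'_\infty)$ and large $l$, the element $\pr(C^l y)$ is a sum of tensors $x \otimes s$ with $([\epsilon] - 1) x = 0$. It is then fixed by $\Gamma$, by Proposition \ref{prop: tower}. Hence $\pr$ induces a map from the $\Gamma$-coinvariants $H_n(B')$ to the flat module $\varinjlim_\psi M$. Modulo $p$ it is the isomorphism $H_1 \cong \varinjlim_C N = \varinjlim_C N_\infty$ of (1). So it is an isomorphism.
\end{proof}

Call $B'$ \emph{saturated} if $S' = \{ s \in S'[1/\varpi] \mid \fm s \subset S' \}$. For any $B'$, the right side (formed with the image of $S'$) is a complete ring with $p$-basis $T$, almost isomorphic to $S'$. So every affine object is functorially covered in $Y_{\afl}$ by a saturated one.

Put $\bar B' = B' \otimes k$. Define $\Omega^d_{\bar B'} \to N(B')$ by
\[
	s \dlog T_1 \wedge \dots \wedge \dlog T_d \mapsto 1 \otimes s .
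\]
This map carries the Cartier operator to $C$. For saturated $B'$ it identifies $\Omega^d_{\bar B'}$ with the $\fm$-torsion of $N(B')$. An element of $N(B')$ fixed by $C$ is killed by every $\varpi^{1/p^l}$. Recall that $C - 1$ is \'etale locally surjective on $\Omega^d$, with kernel $\Omega^d_{\log}$ \cite[(3.1.4)]{Kat86}. Therefore, for saturated $B'$,
\begin{equation} \label{eq: fixed part}
	H_1(B')^{C = 1} = N(B')^{C = 1} = \Gamma(\bar B', \Omega^d_{\log}).
\end{equation}

\begin{Prop} \label{prop: surjective}
The complex $\Sol H_n$ satisfies almost flat descent, and $C - 1$ is surjective on $H_n$ locally for the almost flat topology.
\end{Prop}

\begin{proof}
By Proposition \ref{prop: top cohomology}, we may replace $H_n$ by $N$. The augmented \v{C}ech complex of an almost faithfully flat map is almost exact, so it becomes exact after tensoring with $J$. This gives descent.

Let $B'$ be saturated, and represent an element of $N(B')$ by $y \in \varpi^{-1} S'$. Put $y_l = -\sum_{j < l} \lambda^j y$. Then
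\[
	\lambda y_l - y_l = y - \lambda^l y, \qquad y_l - y_{l+1} = \lambda^l y \in \varpi^{-1/p^l} S'.
\]
Let $R_l$ be the free relatively perfect $S'$-algebra on a variable $z_l$. It is a filtered colimit of polynomial rings, so it is faithfully flat. Define $R_l \to R_{l+1}$ by
\[
	z_l \mapsto \varpi^{1/p^l - 1/p^{l+1}} z_{l+1} + \varpi^{1/p^l} (y_{l+1} - y_l).
\]
The colimit $R$ is relatively perfect and faithfully flat over $S'$. The element $z = y_l + \varpi^{-1/p^l} z_l$ of $R[1/\varpi]$ is independent of $l$, and $\lambda z - z - y \in \varpi^{-1/p^l} R$ for all $l$. So over the saturation of $R/\varpi$, the element $y$ differs from $(C - 1) z$ by a section of $\Omega^d$. That section is \'etale locally in the image of $C - 1$. This calculation takes place in $N_\infty$, which suffices as $\Sol N = \Sol N_\infty$.
\end{proof}

For units $x_1, \dots, x_d$ of $A'$, the cup product of their Kummer classes is the symbol $\{x_1, \dots, x_d\} \in H^d(X', \Lambda_n(d))$. Denote its image in $H_n(B')^{C=1}$ by $t_n(x_1, \dots, x_d)$.

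\begin{Prop} \label{prop: symbols}
Let $B'$ be saturated.
\begin{enumerate}
\item Under \eqref{eq: fixed part}, we have $t_1(x_1, \dots, x_d) = \pm \dlog \bar x_1 \wedge \dots \wedge \dlog \bar x_d$, with a sign depending only on $d$.
\item The map $t_n$ factors through the Milnor $K$-group $K_d^M(\bar B')/p^n$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) This is the usual Hodge--Tate calculation. By Proposition \ref{prop: tower}, the pro-\'etale cohomology $\bigoplus_q H^q(X', \hat\Order(q))$ is the exterior algebra on $\Hom(\Gamma, A'[1/p](1)) = A'[1/p]^d$. Let $\partial$ be the boundary map of
\[
	0 \to \hat\Order(1) \to \mathbb{B}^+_{\mathrm{dR}}/\xi^2 \to \hat\Order \to 0 .
\]
A unit $x$ has the local lifts $[x^\flat]$, so $\partial(x)/x$ is its Kummer class. It also has a lift $\tilde x \in \bS'$. The description of $\gamma_i$ in the proof of Proposition \ref{prop: tower} gives
\[
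	\gamma_i \tilde x - \tilde x \equiv ([\epsilon] - 1) \, T_i \frac{\partial \tilde x}{\partial T_i} \pmod{\xi^2}.
\]
So the image of the $\Z_p(d)$-valued symbol in $H^d(X', \hat\Order(d)) = A'[1/p]$ is $c = \pm \det (T_i x_j^{-1} \partial x_j/\partial T_i)$.

Take $\delta \in \fm_K$ with $|\delta| > |p|$. By almost purity, $\delta$ times the image of the symbol in $H^d(X', \hat\Order^+(d))$ comes from $H^d(\Gamma, A'_\infty(d))$. Its component at $a = 0$ is $\delta c$, as $A'$ is torsion-free. Now apply the map $\hat\Order^+ \to \cJ$ given by $\delta^{-1} \in J$. We find that $\tau$ sends the symbol to $\delta^{-1} \otimes \delta c = 1 \otimes c$.

(2) The kernel $\fm_K A'$ of $A' \to \bar B'$ lies in the Jacobson radical, and symbols satisfy the Steinberg relation. So it is enough to show that $t_n(x_1, \dots, x_d) = 0$ if $x_1 = 1 + \delta_1 \delta_2 y$ with $\delta_i \in \fm_K$ and $y \in A'$. We use induction on $n$, starting from $H_0 = 0$. The algebra $B'' = B'[z^{1/p^\infty}]$ is saturated, and its canonical lifting is $A' \langle z^{1/p^\infty} \rangle$. Consider
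\[
	u = t_n(1 + \delta_1 z y, x_2, \dots, x_d) \in H_n(B'')^{C=1}.
\]
Its image in $H_{n-1}$ is zero by induction. By Proposition \ref{prop: top cohomology} (2), it lies in $H_1(B'')^{C=1} \subset \Omega^d_{\bar B''}$. The two specializations $z \mapsto \delta_2$ (with a choice of roots) and $z \mapsto 0$ agree on $\bar B''$. They send $u$ to $t_n(x_1, \dots, x_d)$ and to $0$.
\end{proof}

\begin{Prop}
Theorem \ref{thm: main} \eqref{item: trace} holds.
\end{Prop}

\begin{proof}
Let $\mathcal{H}_n$ be the almost flat sheaf $H_n^{C=1}$. By Proposition \ref{prop: surjective}, we have $\Sol H_n = R\varepsilon_* \mathcal{H}_n$. The cokernel $H^{d+1}(X', \Lambda_n(d))$ of $C - 1$ sheafifies to zero, which gives the assertion on degrees. By Propositions \ref{prop: top cohomology} (2) and \ref{prop: surjective}, the sheaf $\mathcal{H}_n$ is flat over $\Lambda_n$, and $\mathcal{H}_n/p = \mathcal{H}_1$.

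The ring $\bar B'$ has a $p$-basis, so it is Cartier smooth. For a local Cartier smooth ring with infinite residue field, $\dlog$ identifies $K^M_d/p^n$ with $W_n\Omega^d_{\log}$ \cite[Theorem 0.3]{LM23}. So Proposition \ref{prop: symbols} (2) gives a morphism $\nu_n(d) \to \mathcal{H}_n$, independent of coordinates. It is an isomorphism modulo $p$ by Proposition \ref{prop: symbols} (1) and \eqref{eq: fixed part}. By flatness it is an isomorphism. Thus $\Sol H_n \cong \cK_n$, and we define $\Tr$ to be \eqref{eq: pretrace}. It has the stated effect on symbols by construction.
\end{proof}


\section{Mod $p$ case I: Cartier modules on the generic fiber}

We keep the notation of Section \ref{sec: covers}. The first proposition passes from $\Lambda$-modules to Cartier modules on $X'$. The second passes from $X'$ to $B'$.

\begin{Prop} \label{prop: step one}
For every $F \in D^b(X'_{\et}, \Lambda)$, tensoring with $\cJ$ gives an isomorphism
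\[
	R\Hom_{X'}(F, \Lambda) \isomto R\Hom_{\cR[C]}(F \otimes \cJ, \cJ).
\]
\end{Prop}

\begin{proof}
By adjunction, we must show that $\Lambda \to R\sheafhom_{\cR[C]}(\cJ, \cJ)$ is an isomorphism. In view of \eqref{eq: AS}, it suffices to show that evaluation at the $C$-fixed section $1$ gives $R\sheafhom_{\cR[C]}(\cJ, \cJ) \isomto \Sol \cJ$.

We have $\cJ = \cR \otimes^L_{V/\varpi} J$ and $\varphi_* \cJ = \cR \otimes^L_{V/\varpi} \varphi_* J$. By \eqref{eq: Cartier triangle}, the evaluation map on $U \in X'_{\et}$ is therefore
\[
	R\Hom_{(V/\varpi)[C]}(J, R\Gamma(U, \cJ)) \to \Sol R\Gamma(U, \cJ).
\]
Both sides satisfy pro-\'etale descent, so we may take $U$ affinoid perfectoid. Let $R$ be the tilt of its ring of functions, and put $I = R/R^{\circ\circ}$. Then $R\Gamma(U, \cJ) = R\Hom_V(V/\varpi, I)$ and $\Sol R\Gamma(U, \cJ) = \Sol I$. Using \eqref{eq: Cartier triangle} again, we are reduced to proving that
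\begin{equation} \label{eq: evaluation}
	R\Hom_{V[C]}(J, I) \isomto \Sol I .
\end{equation}

Note that $C$ is bijective on $I$. So \eqref{eq: Cartier triangle} shows that $R\Hom_{V[C]}(M, I) = 0$ if $C = 0$ on $M$, and hence if $C$ is locally nilpotent on $M$. This allows us to replace $J$ by $K^\flat/\fm$.

If $C$ is bijective on $M$, then $R\Hom_{V[C]}(M, I) = \Sol R\Hom_V(M, I)$, where $C$ acts by conjugation. Writing $\fm$ and $K^\flat$ as unions of free modules of rank one, we get
\[
	R\Hom_V(\fm, I) = \varprojlim_l R/\varpi^{-1/p^l} R^{\circ\circ}, \qquad
	R\Hom_V(K^\flat, I) = \varprojlim_l R/\varpi^l R^{\circ\circ} = R .
\]
The transition maps are surjective, and $C$ acts by $p$-th roots. Any element $r$ of the first limit vanishes modulo $\varpi^{-m} R^{\circ\circ}$ for some $m$. Then $C^l r$ vanishes modulo $\varpi^{-m/p^l} R^{\circ\circ}$. So $\sum_l C^l r$ converges, and $C - 1$ is bijective on this limit. We may thus replace $K^\flat/\fm$ by $K^\flat$, and \eqref{eq: evaluation} becomes $\Sol R \to \Sol I$. This is an isomorphism because $\varphi$ is bijective and topologically nilpotent on $R^{\circ\circ}$.
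\end{proof}

\begin{Prop} \label{prop: step two}
For $F \in D^b_{\mathrm{oc}}(X, \Lambda)$, the functor $R\Gamma(X', \,\cdot\,)$ and the map $\tau$ give an isomorphism
\[
	R\Hom_{\cR[C]}(F \otimes \cJ, \cJ(d)) \isomto
	R\Hom_{B'[C]} \bigl( R\Gamma(X', F \otimes \cJ), N(B') \bigr)[-d],
\]
where the left side is taken on $X'$.
\end{Prop}

\begin{proof}
The functor $R\Gamma(X', \,\cdot\,)$ commutes with $\varphi_*$ and with direct sums of uniformly bounded complexes, so the map is compatible with \eqref{eq: Cartier triangle}. Hence it is enough to prove the linear statement, without $C$, for $F \otimes \cJ$ and for $\varphi_*(F \otimes \cJ) \cong F \otimes \cJ'$. These are the derived pullbacks of the complexes $G$ of Proposition \ref{prop: generation} along the morphism of ringed sites $g \colon (X', \cR) \to (X, \cR)$. Write $Q = N(B')$. By adjunction and Proposition \ref{prop: generation} (1), the linear map in question is
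\[
	R\Hom_{\cR}(G, Rg_* \cJ(d)) \to R\Hom_B(R\Gamma(X, G), Q)[-d].
\]
This map is defined for all $G \in D(X_{\et}, \cR)$, and both sides turn direct sums into products. By Proposition \ref{prop: generation} (2), we may take $G = \cJ = J \otimes \cR$. The map is then obtained by applying $R\Hom_{V/\varpi}(J, \,\cdot\,)$ to the cup product map
\begin{equation} \label{eq: cup product}
	R\Gamma \Bigl( \Gamma, \bigoplus_a Q T^a \Bigr)(d) \to R\Hom_B(R\Gamma(\Gamma, B_\infty), Q)[-d].
\end{equation}
Since $J$ is firm, it suffices to show that \eqref{eq: cup product} is an almost isomorphism.

Multiplication followed by projection to the exponent $0$ identifies $Q T^a$ with $\Hom_B(B T^b, Q)$, where $b \in \Delta$ is determined by $a + b \in \Z^d$. It pairs all other components to zero. By the self-duality of the Koszul complex, \eqref{eq: cup product} is the twist of the natural map
\[
	\bigoplus_a R\Gamma(\Gamma, Q T^a) \to \prod_a R\Gamma(\Gamma, Q T^a).
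\]
The cohomology of the $a$-th term is killed by $\zeta_a - 1$. Any given element of $\fm_K$ is divisible by $\zeta_a - 1$ for all but finitely many $a$. So it kills the quotient of the product of the cohomology groups by their sum.
\end{proof}


\section{Mod $p$ case II: duality and conservativity}

\begin{Prop} \label{prop: mod p}
Theorem \ref{thm: main} \eqref{item: duality} holds for $n = 1$.
\end{Prop}

\begin{proof}
Both sides satisfy Zariski descent in $Y'$. So we may assume that $\fX$ is small and $Y' = \Spec B'$. Put $M = R\Gamma(X', F \otimes \cJ)$. For a relatively perfect $B'$-algebra $B''$, the map $S'' \otimes^L_{S'} B' \to B''$ is an almost isomorphism. As $M$ is firm, Proposition \ref{prop: generation} (1) for $B'$ and $B''$ shows that
\[
	S'' \otimes^L_{S'} M \isomto R\Gamma(X_{\Spec B''}, F \otimes \cJ).
\]
This map is $S''[C]$-linear. By \eqref{eq: AS} it gives $\underline{\Sol}\, M \cong R\Psi F$ on $Y'_{\RP}$. Now consider the composite
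\begin{align*}
	R\Hom_{X'}(F, \Lambda(d))
	& \to R\Hom_{\cR[C]}(F \otimes \cJ, \cJ(d)) \\
	& \to R\Hom_{B'[C]}(M, N(B'))[-d] \\
	& \to R\Hom_{S'[C]}(M, N_\infty(B'))[-d] \\
	& \to R\Hom_{Y'_{\RP}}(R\Psi F, \cK_1)[-d].
\end{align*}
It sends $u$ to the result of applying $\underline{\Sol}$ to $\tau \circ R\Gamma(X', u \otimes \cJ)$. The base change map above is functorial for complexes on $X'$, and it is invertible for both $F$ and $\Lambda(d)$. So by Proposition \ref{prop: top cohomology} (1), the composite is $u \mapsto \Tr \circ R\Psi(u)$.

The first, second and fourth maps are isomorphisms by Propositions \ref{prop: step one}, \ref{prop: step two} and \ref{prop: Kato}. For the third, note that $N(B') \to R\Hom_{S'}(B', N_\infty(B'))$ is an almost isomorphism, because the $\varpi$-torsion of $S'$ is almost zero and $N_\infty(B')$ is $\varpi$-divisible. Since $M$ and $\varphi_* M$ are firm, \eqref{eq: Cartier triangle} shows that the third map is an isomorphism.
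\end{proof}

\begin{Prop}
Theorem \ref{thm: main} \eqref{item: conservative} holds.
\end{Prop}

\begin{proof}
As $p$ is nilpotent on $F$, we may replace $F$ by $F \otimes^L_{\Z} \F_p$ and assume that $n = 1$. We may also assume that $\fX$ is small. Put $M = R\Gamma(X, F \otimes \cJ)$ and $B' = B[z^{1/p^\infty}]$. By Proposition \ref{prop: generation} (1),
\[
	R\Psi F(B') = \Sol \Bigl( \bigoplus_{b \in \Z[1/p],\ b \ge 0} M z^b \Bigr), \qquad C(m z^b) = C(m) z^{b/p}.
\]
The exponents $b \in p^{\Z}$ contribute the direct summand
\[
	\bigl( \varinjlim\nolimits_C M \bigr)[-1] = R\Gamma(X, F \otimes \cI_1)[-1].
\]
So this complex is zero. Since $\cJ$ is the kernel of the surjection $\varpi \colon \cI_1 \to \cI_1$, we get $M = 0$. Proposition \ref{prop: generation} (3) gives $F \otimes \cJ = 0$. All stalks of $\cJ$ are nonzero, so $F = 0$.
\end{proof}


\section{General case}

\begin{Prop}
Theorem \ref{thm: main} \eqref{item: duality} holds for all $n$.
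\end{Prop}

\begin{proof}
By truncation and the $p$-adic filtration, we may assume that $F$ is a sheaf killed by $p$. The right adjoint of the forgetful functor from complexes of $\Lambda$-modules to complexes of $\Lambda_n$-modules is $R\sheafhom_{\Lambda_n}(\Lambda, \,\cdot\,)$. It sends $\Lambda_n(d)$ to $\Lambda(d)$ and $\cI_n$ to $\cI_1$. By Proposition \ref{prop: top cohomology} (2), it sends $H_n$ to $H_1$, compatibly with the truncation maps. So it sends the trace for $n$ to the trace for $1$. By adjunction, the assertion is Proposition \ref{prop: mod p}.
\end{proof}

This completes the proof of Theorem \ref{thm: main}. Its left side involves the dual of $F$ formed on $X_{Y'}$. For constructible $F$ we compare this with the dual formed on $X$. The reason that they agree is that $X_{Y'} \to X$ is a product along small discs.

\begin{Prop} \label{prop: base change for duals}
Let $\fX$ be smooth and $Y' \in Y_{\RP}$, and let $g \colon X' = X_{Y'} \to X$ be the projection. For $F \in D^b_{\mathrm{zc}}(X, \Lambda_n)$ we have
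\[
	g^* R\sheafhom(F, \Lambda_n) \isomto R\sheafhom(g^* F, \Lambda_n).
\]
\end{Prop}

\begin{proof}
We may assume that $n = 1$, that $\fX = \Spf A$ is small and that $Y'$ is affine. For a rigid space $U$ over $X$, write $U' = U \times_X X'$. ``Base change'' below means base change along $g$.

First let $i \colon Z \to U$ be a closed immersion of codimension $c$ between smooth rigid $K$-spaces lying over $X$. We claim that $Ri^! \Lambda = \Lambda(-c)[-2c]$, compatibly with base change. By \cite[Theorem 1.18]{Kie67}, we may assume that $Z$ is affinoid and $U = Z \times D^c$ for a closed disc $D$. Consider the given morphism $U \to X$ and the composite $U \to Z \to X$. As $A$ is topologically of finite type, the two homomorphisms $A \to \Order^+(U)$ agree modulo $p$ after we shrink $D$. The definition of $X_{Y'}$ then gives $U' = Z' \times D^c$.

So it suffices to prove that the cycle class gives purity for the zero section of $Z' \times \mathbb{A}^c$, for any locally spatial diamond $Z'$ over $K$. By induction we may take $c = 1$. By excision, it suffices to prove the formulas
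\[
	R\pi_* \Lambda = \Lambda \oplus \Lambda(-1)[-2] \ \text{ for } Z' \times \mathbb{P}^1, \qquad
	R\pi_* \Lambda = \Lambda \ \text{ for } Z' \times \mathbb{A}^1,
\]
where $\pi$ is the projection to $Z'$. For a quasi-compact separated morphism, the stalks of the higher direct images are the cohomology groups of the geometric fibers. This gives the first formula. It also shows that for a closed disc $D_r$ of radius $r$ we have $\pi_* \Lambda = \Lambda$ and $R^q \pi_* \Lambda = 0$ for $q \ge 2$. The restriction from $D_{r'}$ to $D_r$ is zero on $R^1 \pi_* \Lambda$ when $r/r'$ is small. Indeed, over any algebraically closed field, a unit on $D_{r'}$ is then a constant times a function close to $1$ on $D_r$, and so is a $p$-th power there. Exhausting $\mathbb{A}^1$ by discs gives the second formula, and the claim.

Next let $h \colon U \to X$ be the analytification of a regular quasi-projective $A[1/p]$-scheme. We claim that $Rh_* \Lambda$ commutes with base change. By resolution of singularities \cite{Tem08}, $h$ factors through an open immersion $j \colon U \to \bar U$, where $\bar U$ is smooth over $K$ and projective over $X$, and the boundary has strict normal crossings. By the first claim and Mayer--Vietoris, $Rj_* \Lambda$ commutes with base change. Moreover it is a finite extension of shifts of constant sheaves on $\bar U$ and on intersections of boundary components. It remains to treat $Rf_* \Lambda$ for $f$ projective. Its stalks, both over $X$ and over $X'$, are the cohomology groups of the algebraic geometric fibers \cite[Theorem 3.7.2]{Hub96}. These do not change under extensions of algebraically closed fields. This proves the second claim.

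A Zariski-constructible sheaf on the affinoid $X$ comes from a constructible sheaf on $\Spec A[1/p]$ \cite[Theorem 1.7]{Han20}. So we may assume that $F = h_! L$, where $h \colon U \to X$ is a smooth Zariski locally closed subspace of pure codimension $c$ and $L$ is an algebraic local system. By the first claim, $R\sheafhom(F, \Lambda) = Rh_* L^\vee(-c)[-2c]$, and the same formula holds over $X'$. Resolve $L^\vee$ by the \v{C}ech complex of a finite \'etale covering that trivializes it. The second claim applies to each term, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: singular}]
We work with affine objects lying over small opens of $\fP$. Let $r$ be the functor $P'' \mapsto P'' \times_P Y$. We claim that the counit $P(r P'') \to P''$ induces an isomorphism
\begin{equation} \label{eq: excision}
	R\Gamma_Y(P'', \cK_n)[d] \isomto \cK_{\fX}(r P'').
\end{equation}
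By Proposition \ref{prop: top cohomology}, we may replace $\cK_n$ by $N$. If $S''$ is the $\varpi$-adically complete lifting of $P''$, then $R\Gamma_Y(P'', N) = J \otimes^L_V R\Gamma_{\fa}(S'')$. The lifting of $P(r P'')$ is the $\fa$-adic completion of $S''$. So \eqref{eq: excision} follows from Proposition \ref{prop: lifting} (2). Affine \'etale $Y'$-schemes lift to affine \'etale $P(Y')$-schemes. Hence, by \eqref{eq: excision}, the restriction of $\cK_{\fX}$ to $Y'_{\et}$ is the usual complex of sections of $\cK_n[d]$ on $P(Y')_{\et}$ with support in $Y'$. In particular $\cK_{\fX}$ satisfies \'etale descent.

The definition of $R\Psi$ gives $R\Psi(\iota_* F) = (R\Psi F) \circ r$. The last assertion of the theorem thus follows from Theorem \ref{thm: main} \eqref{item: conservative}. This formula also shows that $R\Psi(\iota_* F)$ vanishes over $P \setminus Y$. So the composite
\[
	R\Psi(\iota_* \omega_X) \to R\Psi \Lambda_n(d)[2d] \to \cK_n[d]
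\]
factors uniquely through the sections with support in $Y$. Evaluating at the objects $P(Y')$ gives the trace $R\Psi \omega_X \to \cK_{\fX}$.

Fix $Y'$. Put $P' = P(Y')$, and let $U'$ be the diamond attached to $P'$ over the generic fiber of $\fP$. The functor $r$, from affine objects over $P'$ to affine objects over $Y'$, has the fully faithful left adjoint $P(\,\cdot\,)$ by \eqref{eq: adjunction}. So composition with $r$ is fully faithful on complexes of presheaves. We obtain
\begin{align*}
	R\Hom_{Y'_{\RP}}(R\Psi F, \cK_{\fX})
	& \cong R\Hom_{P'_{\RP}}(R\Psi(\iota_* F), \cK_{\fX} \circ r) \\
	& \cong R\Hom_{P'_{\RP}}(R\Psi(\iota_* F), \cK_n[d]) \\
	& \cong R\Hom_{U'}(\iota_* F, \Lambda_n(d)[2d]) \\
	& \cong R\Gamma(U', \iota_* D_X F) = R\Psi(D_X F)(Y').
\end{align*}
The second isomorphism uses \eqref{eq: excision} and the vanishing over $P \setminus Y$. The third is Theorem \ref{thm: main} \eqref{item: duality}, and the fourth is Proposition \ref{prop: base change for duals}. Read from right to left, the composite applies $R\Psi$ to a morphism $F \to \omega_X$ and then composes with the trace. So it is the map induced by the pairing. Applying this result to $D_X F$ and using $F \isomto D_X D_X F$, we obtain the assertion for the other factor.
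\end{proof}


\end{document}
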